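# On the volume of a line bundle, to second order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boucksom's volume formula computes the leading term of $h^0(X,kL)$ from the absolutely continuous parts of positive currents. We show that, once the class of the currents is shifted by $\frac12c_1(X)$, the same formula computes $h^0(X,kL)$ up to $O(k^{n-2})$ for every big line bundle $L$. This remainder is optimal. The result follows from one inequality valid on the whole Picard group. We deduce a two-term expansion for every line bundle of positive Kodaira–Iitaka dimension on a compact complex manifold, and the sharp rate in Fujita's approximation theorem. The proof combines multiplier ideals with reduction modulo $p$.

## 1. Introduction

Let $X$ be a connected compact complex manifold of dimension $n$. A line bundle $L$ on $X$ has volume
$$v(L)=\limsup_{k\to\infty}\frac{n!}{k^n}h^0(X,kL),$$
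and is big when $v(L)>0$. By homogeneity, $v$ is also defined on $\mathbf Q$-line bundles. Our starting point is the following result of [Bou02], where $T_{ac}$ is the absolutely continuous part of a current $T$.

**Theorem 1.1 (Boucksom).** *Assume that $X$ is Kähler and $L$ is pseudoeffective. Then $v(L)$ is the maximum of $\int_XT_{ac}^n$ over the closed positive currents $T\in c_1(L)$. For each Kähler form $\omega$ of volume one, some maximizer satisfies $T_{ac}^n=v(L)\,\omega^n$ almost everywhere.*

Later work has weakened the Kähler assumption ([Pop08], [BGL24]) and established the differentiability of the volume ([BFJ09], [Tos26]). As far as $h^0(X,kL)$ is concerned, these results are about the leading term.

The lower-order terms form the classical Riemann–Roch problem. For a big line bundle on a projective surface, $h^0(X,kL)$ is a quadratic polynomial plus a bounded function [Zar62], and that function is eventually periodic [CS93]. In higher dimension there may be no Zariski decomposition on any model of $X$, and the volume may be irrational [CS93]. Upper bounds with an error $O(k^{n-1})$ are known [Che15], and the second term is known when $L$ is nef and big. For a general big $L$, the natural candidate involves the positive intersection number of [BFJ09],
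$$\langle L^{n-1}\rangle\cdot G=\frac1n\,\frac{d}{dt}\Big|_{t=0}v(L+tG).$$
Li [Li21] singled out $\langle L^{n-1}\rangle\cdot K_X$ as a "first Riemann–Roch coefficient" in his work on K-stability. To my knowledge, it has not been shown that $h^0(X,kL)$ has a second coefficient at all. We prove:

**Theorem 1.2.** *Let $L$ be a big line bundle and $E$ a holomorphic vector bundle of rank $r$ on a compact complex manifold $X$. Then*
$$h^0(X,kL\otimes E)=r\,\frac{v(L)}{n!}\,k^n+\frac{\langle L^{n-1}\rangle\cdot\left(\det E-\frac r2K_X\right)}{(n-1)!}\,k^{n-1}+O(k^{n-2}).$$
*In particular, if $X$ is Kähler,*
$$h^0(X,kL)=\frac1{n!}\max_T\int_XT_{ac}^n+O(k^{n-2}),$$
*where $T$ ranges over the closed positive currents in $k\,c_1(L)+\frac12c_1(X)$.*

The remainder cannot be improved. For every $n\ge3$ there are examples with no third term, even if periodic coefficients are allowed (§4.5.2).

Theorem 1.2 comes from a non-asymptotic inequality, in which no positivity is assumed of $L$.

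**Theorem 1.3.** *Let $X$ be a projective manifold, $H$ a very ample line bundle and $E$ a vector bundle of rank $r$. There are $m,C>0$ such that every line bundle $L$ on $X$ satisfies*
$$\Big|h^0(X,L\otimes E)-\frac r{n!}\,v\Big(L+\frac{\det E}r-\frac{K_X}2\Big)\Big|\le C\big(v(L+mH)-2v(L)+v(L-mH)\big).$$
*The right-hand side is $O\big((1+\|L\|)^{n-2}\big)$ on every closed cone of numerical classes whose nonzero elements are big.*

The expansion extends to all Kodaira–Iitaka dimensions.

**Theorem 1.4.** *Let $L$ be a line bundle of Kodaira–Iitaka dimension $\kappa\ge1$ on a compact complex manifold $X$. Let $e$ be the greatest common divisor of the $k\ge1$ with $h^0(X,kL)\neq0$. There are a constant $\gamma_0>0$ and a periodic function $\gamma_1$ such that*
$$h^0(X,keL)=\gamma_0\,k^{\kappa}+\gamma_1(k)\,k^{\kappa-1}+O(k^{\kappa-2}).$$

Theorem 1.1 rests on Fujita's approximation theorem ([Fuj94], [DEL00]), which we sharpen as well. If $L$ has a nonzero section, let $\mu:\widetilde X\to X$ resolve the base ideal of $|L|$. Write $\mu^*L=P+D$, with $P$ the base-point-free moving part and $D$ the fixed part, and put $L^{[n]}=P^n$. If $L$ has no section, put $L^{[n]}=0$. Fujita's theorem says that $(kL)^{[n]}/k^n\to v(L)$.

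**Theorem 1.5.** *For a big line bundle $L$ on a compact complex manifold,*
$$0\le v(L)-\frac{(kL)^{[n]}}{k^n}\le\frac C{k^2}.$$
*The exponent $2$ is optimal.*

The heart of the proof is a trapezoid rule: $v(L)/n!$ is the average of $h^0(L)$ and $h^0(L+K_X)$, up to a second difference of the volume. As in [DEL00], a multiplier ideal provides a very positive subsheaf $\mathcal F\subset\mathcal O(L)$ which contains nearly all sections. We compare both quantities with the top Chern character of $\mathcal F$, using Frobenius pull-backs for the volume.

Two earlier ideas enter here. Frobenius was used to extract second coefficients of Hilbert–Kunz functions by Huneke, McDermott and Monsky [HMM04] and by Kurano [Kur06]. Deducing the vanishing for Frobenius pull-backs from regularity is due to Arapura [Ara04].

We do not address the conjecture of [Bou02] on transcendental classes over non-Kähler manifolds.

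## 2. Preliminary tools

Until §4.3, $X$ is a complex projective manifold, $H$ is very ample and $K=K_X$. We write $h(L)=h^0(X,L)$, and fix an integer
$$c>n\quad\text{such that }(c-n)H-K\text{ is ample.}$$

### 2.1. Second differences

We use three known properties of the volume.

**(V1)** On a smooth projective variety over any algebraically closed field, the upper limit defining $v(L)$ is a limit ([Laz04, §11.4], [Tak07], [LM09]).

**(V2)** The volume extends to a continuous function on the space $N^1(X)_{\mathbf R}$ of numerical classes, homogeneous of degree $n$. It is positive exactly on the open cone of big classes, and $v^{1/n}$ is concave there ([Laz04, §§2.2, 11.4], or [LM09] in any characteristic).

**(V3)** The volume is $C^1$ on the big cone, with differential $n\langle x^{n-1}\rangle$ at $x$ [BFJ09].

For a function $g$ on an abelian group, put $\Delta_Ag(x)=g(x+A)-g(x)$. Then
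$$\Delta_{A+B}=\Delta_A+\Delta_B+\Delta_A\Delta_B.\tag{2.1}$$

**Lemma 2.1.** *For a coherent sheaf $\mathcal G$ and very ample $A,B$,*
$$h^0(\mathcal G(A+B))-h^0(\mathcal G(B))\ \ge\ h^0(\mathcal G(A))-h^0(\mathcal G).$$
*Hence $\Delta_A\Delta_Bh\ge0$. Moreover $\Delta_A\Delta_Bv\ge0$ for all ample real classes $A,B$.*

*Proof.* Choose $s\in H^0(A)$ vanishing at no associated point of $\mathcal G$. Let $\mathcal Q$ be the cokernel of the injection $s:\mathcal G\to\mathcal G(A)$. Choose $t\in H^0(B)$ vanishing at no associated point of $\mathcal Q$.

The right-hand side is the dimension of the image of $H^0(\mathcal G(A))$ in $H^0(\mathcal Q)$. Multiplication by $t$ embeds this image in the image of $H^0(\mathcal G(A+B))$ in $H^0(\mathcal Q(B))$, whose dimension is the left-hand side. The statement on $v$ follows from (V1) for rational classes, and then by continuity. ∎

In particular $t\mapsto v(x+tH)$ is convex. So
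$$\delta_m(x):=v(x+mH)-2v(x)+v(x-mH)=\Delta_{mH}^2v(x-mH)$$
is nonnegative and nondecreasing in $m\ge0$.

**Lemma 2.2.** *Let $g$ be either $h$ on $\operatorname{Pic}(X)$ or $v$ on $N^1(X)_{\mathbf R}$. Given $G,G_1,G_2$ in that group, there is an integer $m$ such that, for all $x$,*
$$|\Delta_{G_1}\Delta_{G_2}g(x+G)|\le4\,\Delta_{mH}^2g(x-mH).$$

*Proof.* Suppose first that $G_1,G_2$ are very ample (or ample, if $g=v$). For every large $\ell$, so are all six summands in
$$2\ell H=(\ell H+G)+G_1+(\ell H-G-G_1),\qquad 2\ell H=\ell H+G_2+(\ell H-G_2).$$
Telescoping along these two decompositions writes $\Delta^2_{2\ell H}g(x-2\ell H)$ as a sum of nine mixed differences. They are nonnegative by Lemma 2.1, and the middle one is $\Delta_{G_1}\Delta_{G_2}g(x+G)$.

In general, write each $G_i$ as a difference of two such classes. The identity $\Delta_{A-B}g(x)=\Delta_Ag(x-B)-\Delta_Bg(x-B)$ then reduces the claim to four terms of the previous type. ∎

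**Notation.** A quantity $Q(L)$, defined for all line bundles $L$, is $O(\delta)$ if $|Q(L)|\le C\delta_m(L)$ for some $m,C$ independent of $L$. By Lemma 2.2, $Q(L+G)$ is then also $O(\delta)$ for every fixed $G$.

**Lemma 2.3.** *(i) Let $\Gamma\subset N^1(X)_{\mathbf R}$ be a closed cone whose nonzero elements are big. For fixed $m$, we have $\delta_m(x)\le C(1+\|x\|)^{n-2}$ on $\Gamma$.*

*(ii) For a big class $x$ and any class $G$, as $t\to+\infty$,*
$$v(tx+G)=t^nv(x)+nt^{n-1}\langle x^{n-1}\rangle\cdot G+O(t^{n-2}).$$

This is a form of the $C^{1,1}$ regularity observed by Cao and Tosatti (see [Tos26]). We include the proof.

*Proof.* (i) We may assume that $\|x\|$ is large. Put $u=v(x)^{1/n}$ and $u_\pm=v(x\pm mH)^{1/n}$. The function $v^{1/n}$ is concave on the big cone, hence locally Lipschitz there, and it is homogeneous of degree one. Thus $u_++u_-\le2u$ and $|u_\pm-u|\le C$. The binomial formula gives
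$$\delta_m(x)=nu^{n-1}(u_++u_--2u)+O(\|x\|^{n-2})\le C\|x\|^{n-2}.$$

(ii) By (i) and Lemma 2.2, $|\Delta_G^2v(tx)|\le Ct^{n-2}$ for $t\ge1$. Put $\psi(s)=(v(x+sG)-v(x))/s$. By homogeneity, the last bound gives $|\psi(2s)-\psi(s)|\le Cs$ for $0<s\le1$. Summing over $s/2,s/4,\dots$ and using (V3), we get $\psi(s)=n\langle x^{n-1}\rangle\cdot G+O(s)$. Take $s=1/t$. ∎

### 2.2. Regularity and multiplier ideals

A coherent sheaf $\mathcal G$ is *regular* if $H^i(\mathcal G(-iH))=0$ for all $i>0$. By Mumford's theorem [Laz04, §1.8], such a sheaf is globally generated. Moreover, for $t\ge0$, the sheaf $\mathcal G(tH)$ is regular and $H^0(\mathcal G)\otimes H^0(tH)\to H^0(\mathcal G(tH))$ is onto. Fix $\rho\ge1$ such that $\mathcal O(\rho H)$ is regular.

**Definition 2.4.** Let $a\ge1$. A coherent sheaf $\mathcal F$ is *$a$-resolved* if there are exact sequences
$$0\to\mathcal K_{i+1}\to\mathcal O(a_iH)^{\oplus N_i}\to\mathcal K_i\to0,\qquad0\le i<n,\tag{2.2}$$
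with $\mathcal K_0=\mathcal F$ and all $a_i\ge a$.

Suppose an exact functor $\Phi$ sends the middle terms of (2.2) to coherent sheaves without higher cohomology. Then
$$H^l(\Phi\mathcal F)\simeq H^{l+n}(\Phi\mathcal K_n)=0\qquad(l>0).\tag{2.3}$$
We shall use this when $\Phi$ is the tensor product with a vector bundle, or a Frobenius pull-back.

**Lemma 2.5** (cf. [Ara04]). *If $\mathcal F(-(a+(n-1)\rho)H)$ is regular, then $\mathcal F$ is $a$-resolved.*

*Proof.* Let $\mathcal G$ be regular, and let $\mathcal K$ be the kernel of $H^0(\mathcal G)\otimes\mathcal O\to\mathcal G$. We claim that $\mathcal K(\rho H)$ is regular.

The group $H^1(\mathcal K((\rho-1)H))$ vanishes because the multiplication map above is onto and $H^1(\mathcal O((\rho-1)H))=0$. For $i\ge2$, the group $H^i(\mathcal K((\rho-i)H))$ lies between $H^{i-1}(\mathcal G((\rho-i)H))=0$ and $H^i(\mathcal O((\rho-i)H))=0$. This proves the claim. Iterating it gives (2.2) with $a_i=a+(n-1-i)\rho$. ∎

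Finally, the asymptotic multiplier ideal $\mathcal J=\mathcal J(\|M\|)$ of a big line bundle $M$ has the following properties [Laz04, 11.2.10 and 11.2.12].

**(J1)** $H^0(\mathcal O(M)\otimes\mathcal J)=H^0(\mathcal O(M))$.

**(J2)** $H^i(\mathcal O(K+M+B)\otimes\mathcal J)=0$ for $i>0$ and $B$ ample.

## 3. Volume and Frobenius

### 3.1. Reduction modulo $p$

Suppose given finitely many projective manifolds (among them $X$), coherent sheaves and morphisms. They are all defined over a finitely generated subring $R\subset\mathbf C$. We may assume that the manifolds have smooth projective models over $R$, with geometrically connected fibres.

Since $R$ is countable and Jacobson, there is a sequence of closed points $s_j\in\operatorname{Spec}R$ which eventually lies in every nonempty open subset. Let $X_j$ be the geometric fibre over $s_j$ and $p_j$ its characteristic, so that $p_j\to\infty$. We keep the same letters for the reductions of our sheaves. We write $h_j$ and $v_j$ for $h^0$ and the volume on $X_j$.

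Generic flatness, semicontinuity and relative Serre vanishing give the following standard facts.

- For $j$ large, a given exact sequence stays exact, a given ample or very ample bundle stays so, and a given sheaf has the same cohomology dimensions as on $X$. Chern numbers are also preserved [Ful98, §20.3].
- For every $j$ and every line bundle $M$ on the model, $h_j(M)\ge h(M)$.
- Given $G$ and an ample $B$, there are $q_0,j_0$ with $H^i(X_j,G+qB)=0$ for all $i>0$, $q\ge q_0$ and $j\ge j_0$.

In every use below, the data are fixed before $j\to\infty$. No uniformity of $R$ or $j_0$ with respect to $L$ is needed.

Let $F$ be the absolute Frobenius of $X_j$, which is finite and flat. For $q=p_j^e$ with $e\ge1$, the sheaf $\mathcal B_q=F^e_*\mathcal O_{X_j}$ is locally free of rank $q^n$. By the projection formula, $h^0(M\otimes\mathcal B_q)=h_j(qM)$. Write $\nabla g(M)=g(M)-g(M-H)$.

**Lemma 3.1.** *For $j$ large and every $q=p_j^e$, the bundles $\mathcal B_q(cH)$ and $\mathcal B_q^\vee(cH)$ are globally generated. Every line bundle $M$ on $X_j$ then satisfies*
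$$q^nh_j(M-cH)\le h_j(qM)\le q^nh_j(M+cH),\tag{3.1}$$
$$q^n\nabla h_j(M-cH)\le h_j(qM)-h_j(q(M-H))\le q^n\nabla h_j(M+cH).\tag{3.2}$$

*Proof.* Duality for the finite map $F^e$ gives $\mathcal B_q^\vee\simeq F^e_*\mathcal O((1-q)K)$. Hence, for $1\le i\le n$,
$$H^i(\mathcal B_q((c-i)H))\simeq H^i(q(c-i)H),$$
$$H^i(\mathcal B_q^\vee((c-i)H))\simeq H^i\big(K+q((c-i)H-K)\big).$$
The bundles $(c-i)H$ and $(c-i)H-K$ are ample, and $q\ge p_j$. So these groups vanish for $j$ large. Both $\mathcal B_q(cH)$ and $\mathcal B_q^\vee(cH)$ are therefore regular, hence globally generated.

Take a smooth $S\in|H|$ on $X_j$. General sections of the two bundles give maps
$$\mathcal O(-cH)^{\oplus q^n}\to\mathcal B_q\to\mathcal O(cH)^{\oplus q^n}$$
which are isomorphisms at a point of each component of $S$. These maps are injective, and so are their restrictions to $S$. Tensoring with $M$ gives (3.1).

For a vector bundle $\mathcal E$, the number $h^0(\mathcal E)-h^0(\mathcal E(-H))$ is the dimension of the image of $H^0(\mathcal E)$ in $H^0(\mathcal E|_S)$. It can only increase along the two maps, which gives (3.2). ∎

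**Proposition 3.2.** *For a line bundle $M$ on $X$ defined over $R$,*
$$\lim_{j\to\infty}\frac{n!}{p_j^n}\,h_j(p_jM)=v(M).$$

*Proof.* The lower limit is at least $v(M)$, by semicontinuity and (V1).

Letting $e\to\infty$ in (3.1) gives, for every line bundle $N$ on $X_j$,
$$n!\,h_j(N-cH)\le v_j(N)\le n!\,h_j(N+cH).$$
Fix $m\ge1$ and take $j$ so large that $p=p_j\ge mc$. Then $p(mM+H)-m(pM+cH)$ is effective, so
$$n!\,h_j(pM)\le v_j(pM+cH)\le\frac{p^n}{m^n}\,v_j(mM+H)\le\frac{p^n}{m^n}\,n!\,h_j(mM+(c+1)H).$$
For $j$ large, the last dimension equals $h(mM+(c+1)H)$. Restriction to a divisor in $|(c+1)H|$ shows that this is $h(mM)+O(m^{n-1})$. Let $j\to\infty$ and then $m\to\infty$. ∎

**Corollary 3.3.** *For fixed line bundles $G,G_1,G_2$, we have $\Delta_{G_1}\Delta_{G_2}h(L+G)=O(\delta)$.*

*Proof.* Take $q=p_j$ in (3.2) and let $j\to\infty$. For every line bundle $M$ on $X$ we obtain
$$n!\,\nabla h(M-cH)\le\nabla v(M)\le n!\,\nabla h(M+cH).\tag{3.3}$$
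By Lemma 2.1, $\nabla h(L+tH)$ is nondecreasing in the integer $t$. So for $m\ge1$,
$$\begin{aligned}\Delta^2_{mH}h(L-mH)&\le m\big(\nabla h(L+mH)-\nabla h(L-(m-1)H)\big)\\&\le\frac m{n!}\big(\nabla v(L+(m+c)H)-\nabla v(L-(m+c-1)H)\big)\\&=\frac m{n!}\big(\delta_{m+c}(L)-\delta_{m+c-1}(L)\big)\ \le\ \frac m{n!}\,\delta_{m+c}(L).\end{aligned}$$
Now apply Lemma 2.2. ∎

By (2.1), the map $G\mapsto\Delta_Gh(L)$ is therefore additive up to $O(\delta)$.

### 3.2. The top Chern character

For a coherent sheaf $\mathcal F$, we write $\operatorname{ch}_n(\mathcal F)$ for the degree of the top component of its Chern character.

**Proposition 3.4.** *Let $\mathcal F\subset\mathcal O(L)$ be a $1$-resolved coherent subsheaf. Then*
$$\operatorname{ch}_n(\mathcal F)\le\frac{L^{[n]}}{n!}\le\frac{v(L)}{n!}\le\operatorname{ch}_n(\mathcal F)+h(L+cH)-h^0(\mathcal F(cH)).$$

*Proof.* Reduce modulo $p=p_j$ the inclusion $\mathcal F\subset\mathcal O(L)$, the sequences (2.2), and a finite locally free resolution of $\mathcal F$.

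The functor $F^*$ is exact. It sends $\mathcal O(a_iH)$ to $\mathcal O(pa_iH)$, which has no higher cohomology for $j$ large. By (2.3), neither has $F^*\mathcal F$. By the splitting principle, $F^*$ multiplies the component of degree $i$ of the Chern character by $p^i$. The Hirzebruch–Riemann–Roch formula on $X_j$ [Ful98, §15.2] now gives
$$h^0(X_j,F^*\mathcal F)=\chi(X_j,F^*\mathcal F)=p^n\operatorname{ch}_n(\mathcal F)+O(p^{n-1}).\tag{3.4}$$

*The first two inequalities.* If $h(L)=0$, then $\mathcal F=0$, since $\mathcal F$ is globally generated, and they are clear. Otherwise write $\mu^*L=P+D$ as in the introduction, with $\widetilde X$ projective. Then $L^{[n]}=v(P)\le v(L)$.

Since $\mathcal F$ is generated by sections of $L$, the map $\mu^*\mathcal F\to\mathcal O(\mu^*L)$ factors through $\mathcal O(P)$. Reduce this factorization modulo $p$ and pull it back by Frobenius. We find that $\mu^*$ sends the subspace $H^0(X_j,F^*\mathcal F)$ of $H^0(X_j,pL)$ into $H^0(\widetilde X_j,pP)$. By (3.4) and Proposition 3.2 on $\widetilde X$, we get $n!\operatorname{ch}_n(\mathcal F)\le v(P)$.

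*The last inequality.* The bundle $\mathcal B_p^\vee(cH)$ has rank $p^n$ and is globally generated, so it is generated by $N=p^n+n$ general sections. Dually, we get a locally split injection
$$\mathcal B_p\to\mathcal O(cH)^{\oplus N}.$$
It stays injective after tensoring with $\mathcal T=\mathcal O(L)/\mathcal F$. Thus the image of $H^0(L\otimes\mathcal B_p)$ in $H^0(\mathcal T\otimes\mathcal B_p)$ embeds in $N$ copies of the image of $H^0(L+cH)$ in $H^0(\mathcal T(cH))$. For $j$ large, this reads
$$h_j(pL)-h^0(X_j,F^*\mathcal F)\le(p^n+n)\big(h(L+cH)-h^0(X,\mathcal F(cH))\big).$$
Divide by $p^n$, and use (3.4) and Proposition 3.2. ∎

## 4. The second term

### 4.1. An approximate Zariski decomposition

**Lemma 4.1.** *Fix $a\ge1$. To every line bundle $L$ one can attach an $a$-resolved subsheaf $\mathcal F_L\subset\mathcal O(L)$ such that, for each fixed integer $d$,*
$$h(L+dH)-h^0(\mathcal F_L(dH))=O(\delta).\tag{4.1}$$

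*Proof.* Put $a_0=a+(n-1)\rho$, $b=a_0+c$ and $M=L-bH$. Define
$$\mathcal F_L=\mathcal O(L)\otimes\mathcal J(\|M\|)\ \text{ if $M$ is big},\qquad\mathcal F_L=0\ \text{ otherwise.}$$
For $1\le i\le n$ we have
$$L-(a_0+i)H=K+M+\big((c-i)H-K\big),$$
and the last summand is ample. By (J2), $\mathcal F_L(-a_0H)$ is regular. By Lemma 2.5, $\mathcal F_L$ is $a$-resolved.

Let $\varepsilon(t)=h(L+tH)-h^0(\mathcal F_L(tH))\ge0$. We claim that $\varepsilon(t)=0$ for $t<-b$. If $M$ is not big, then $M-iH$ has no nonzero section for $i\ge1$, and the claim holds. If $M$ is big and $s\in H^0(M-iH)$, then $s\cdot H^0(iH)$ vanishes along $\mathcal J(\|M\|)$ by (J1). As $iH$ is globally generated, so does $s$. This proves the claim.

By Lemma 2.1, $t\mapsto h^0(\mathcal F_L(tH))$ is convex. So Corollary 3.3 gives, for each fixed $t$,
$$\varepsilon(t+2)-2\varepsilon(t+1)+\varepsilon(t)\le\Delta_H^2h(L+tH)=O(\delta).$$
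Summing twice, starting from $t=-b-2$, gives (4.1). ∎

**Lemma 4.2.** *Let $E$ be a fixed vector bundle of rank $r$, and put*
$$\lambda_L(E)=r\,h(L)+\Delta_{\det E}h(L).$$
*Then both $h^0(L\otimes E)$ and $h^0(\mathcal F_L\otimes E)$ equal $\lambda_L(E)+O(\delta)$.*

*Proof.* The bundle $E$ has a filtration by coherent subsheaves whose quotients are torsion-free of rank one. Their double duals $G_1,\dots,G_r$ are line bundles with sum $\det E$. By the additivity noted after Corollary 3.3,
$$h^0(\mathcal F_L\otimes E)\le h^0(L\otimes E)\le\sum_ih(L+G_i)=\lambda_L(E)+O(\delta).\tag{4.2}$$

Choose an exact sequence of vector bundles $0\to E\to\mathcal O(dH)^{\oplus N}\to Q\to0$. The same additivity gives
$$\lambda_L(E)+\lambda_L(Q)=N\,h(L+dH)+O(\delta).$$
Let $\mathcal G$ be $\mathcal O(L)$ or $\mathcal F_L$. The sequence is locally split, so it stays exact after tensoring with $\mathcal G$. Using the left exactness of $H^0$, then (4.1) and (4.2) for $Q$, we get
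$$\begin{aligned}h^0(\mathcal G\otimes E)&\ge N\,h^0(\mathcal G(dH))-h^0(L\otimes Q)\\&\ge N\,h(L+dH)-\lambda_L(Q)+O(\delta)=\lambda_L(E)+O(\delta).\end{aligned}$$
∎

### 4.2. The trapezoid rule

**Theorem 4.3.** *As $L$ ranges over all line bundles on $X$,*
$$h(L)+h(L+K)=\frac2{n!}\,v(L)+O(\delta),\qquad v(L)-L^{[n]}=O(\delta).$$

*Proof.* The Chern character identifies the rational Grothendieck group of vector bundles on $X$ with the rational Chow ring [Ful98, 15.2.16]. So there are bundles $E_+,E_-$ and an integer $N\ge1$ with
$$\operatorname{ch}(E_+)-\operatorname{ch}(E_-)=2N\operatorname{td}(X)^{-1}=2N\Big(1+\frac K2+\cdots\Big).$$
Their ranks differ by $2N$. After replacing $E_\pm$ and $N$ by multiples to remove torsion, we also have $\det E_+-\det E_-=NK$ in $\operatorname{Pic}(X)$.

Choose $a\ge1$ such that $E_\pm(tH)$ have no higher cohomology for $t\ge a$, and take $\mathcal F_L$ from Lemma 4.1. By (2.3), the sheaves $\mathcal F_L\otimes E_\pm$ have no higher cohomology. Riemann–Roch and Lemma 4.2 give
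$$\begin{aligned}2N\operatorname{ch}_n(\mathcal F_L)&=h^0(\mathcal F_L\otimes E_+)-h^0(\mathcal F_L\otimes E_-)\\&=2N\,h(L)+N\Delta_Kh(L)+O(\delta)\\&=N\big(h(L)+h(L+K)\big)+O(\delta).\end{aligned}$$
On the other hand, Proposition 3.4 and (4.1) show that $\operatorname{ch}_n(\mathcal F_L)$, $L^{[n]}/n!$ and $v(L)/n!$ agree up to $O(\delta)$. ∎

*Proof of Theorem 1.3.* Add the first formula of Theorem 4.3 for $L$ and for $L-K$. The result can be written
$$4h(L)+\Delta_K^2h(L-K)=\frac4{n!}\,v\Big(L-\frac K2\Big)+\frac2{n!}\,\Delta^2_{K/2}v(L-K)+O(\delta).$$
Both second differences are $O(\delta)$, by Corollary 3.3 and Lemma 2.2. Hence $n!\,h(L)=v(x)+O(\delta)$, where $x=L-K/2$.

Apply this to $L$ and to $L+\det E$ in Lemma 4.2:
$$n!\,h^0(L\otimes E)=r\,v(x)+\Delta_{\det E}v(x)+O(\delta).$$
By (2.1) and Lemma 2.2, $\Delta_{\det E}v(x)=r\,\Delta_{(\det E)/r}v(x)+O(\delta)$. This proves the inequality. The last assertion is Lemma 2.3(i). ∎

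### 4.3. Big line bundles

*Proof of Theorems 1.2 and 1.5.* Suppose first that $X$ is projective. Theorem 1.3 gives
$$h^0(kL\otimes E)=\frac r{n!}\,v\Big(kL+\frac{\det E}r-\frac K2\Big)+O(k^{n-2}),\tag{4.3}$$
and Lemma 2.3(ii) turns this into the stated expansion. Theorem 4.3 and Lemma 2.3(i) give $0\le v(kL)-(kL)^{[n]}\le Ck^{n-2}$. Optimality is proved in §4.5.2.

In general, $X$ carries a big line bundle, so it is Moishezon. It therefore has a smooth projective modification $\pi:X'\to X$ (see [Uen75]). Dimensions of spaces of sections, volumes and the numbers $(kL)^{[n]}$ are unchanged by $\pi^*$.

Write $K_{X'}=\pi^*K_X+Z$, with $Z$ effective and exceptional. By Hartogs' theorem, $v(\pi^*L+tZ)=v(L)$ for rational $t\ge0$. By (V3), $\langle(\pi^*L)^{n-1}\rangle\cdot Z=0$. So the expansion on $X'$ is the required one on $X$.

Finally, if $X$ is Kähler, then it is projective. The formula with currents is (4.3), combined with Theorem 1.1 for the line bundle $2kL-K_X$, which is big for $k$ large. ∎

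### 4.4. Arbitrary Kodaira–Iitaka dimension

We descend $L$ to a big $\mathbf Q$-divisor on a base of dimension $\kappa$. This is a standard device (cf. [FM00]).

*Proof of Theorem 1.4.* The quotients of two sections of a common multiple of $L$ form a subfield of the field of meromorphic functions of $X$. This subfield is finitely generated, of transcendence degree $\kappa$ (see [Uen75]). By resolution of singularities and Hironaka's flattening theorem [Hir75], there exist:

- a projective manifold $Y$ with this function field;
- a modification $X'\to X$ with $X'$ normal;
- a surjective holomorphic map $f:X'\to Y$ which induces the inclusion of fields and has all fibres of dimension $n-\kappa$.

Every prime divisor $\Gamma\subset X'$ thus maps onto $Y$ or onto a prime divisor $Z\subset Y$. In the second case, let $m_\Gamma$ be the multiplicity of $\Gamma$ in $f^*Z$.

Choose $l\ge1$ and nonzero sections $s_0$ of $leL$ and $s_1$ of $(l+1)eL$. View $s=s_1/s_0$ as a meromorphic section of $eL$ on $X'$. Every nonzero section $t$ of $keL$ has the form $s^kf^*g$, where $g$ is the rational function on $Y$ given by $f^*g=t\,s_0^k/s_1^k$. Applied to $t=s_0$, this shows that $s$ has no pole along a divisor which maps onto $Y$.

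Define a $\mathbf Q$-divisor on $Y$ by
$$D=\sum_Z\Big(\min_{f(\Gamma)=Z}\frac{\operatorname{ord}_\Gamma s}{m_\Gamma}\Big)Z.$$
Since $X'$ is normal, $s^kf^*g$ is holomorphic exactly when $k\operatorname{ord}_\Gamma s+m_\Gamma\operatorname{ord}_Zg\ge0$ for all $\Gamma$ over all $Z$. This means $\operatorname{div}g+kD\ge0$. Therefore
$$h^0(X,keL)=h^0(Y,\lfloor kD\rfloor),$$
and $D$ is big.

The fractional part $\{kD\}$ is periodic in $k$, so it takes finitely many values. Theorem 1.3 and Lemma 2.3(ii) on $Y$ give
$$h^0(X,keL)=\frac{v(D)}{\kappa!}\,k^\kappa-\frac{\langle D^{\kappa-1}\rangle\cdot\big(\{kD\}+\frac12K_Y\big)}{(\kappa-1)!}\,k^{\kappa-1}+O(k^{\kappa-2}).$$
∎

### 4.5. Miscellaneous

#### 4.5.1. The boundary of the pseudoeffective cone

Let $X$ be projective and $L$ pseudoeffective. Following [BFJ09], define $\langle L^{n-1}\rangle$ as the limit of $\langle(L+B)^{n-1}\rangle$ as the ample class $B$ tends to $0$.

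**Corollary 4.4.** *Let $m$ be given by Theorem 1.3 for $E=\mathcal O_X$. Let $G$ be a line bundle such that $G-mH$ and $G-K_X/2$ are ample. Then every pseudoeffective $L$ satisfies*
$$h^0(X,kL+G)=\frac{v(L)}{n!}\,k^n+\frac{\langle L^{n-1}\rangle\cdot(G-\frac12K_X)}{(n-1)!}\,k^{n-1}+o(k^{n-1}).$$

*Proof.* For $B$ ample, integrating (V3) along the segment from $L$ to $L+B/k$ gives
$$v(kL+B)=k^nv(L)+nk^{n-1}\langle L^{n-1}\rangle\cdot B+o(k^{n-1}).$$
Taking $B=G$ and $B=G\pm mH$ shows that $\delta_m(kL+G)=o(k^{n-1})$. Now apply Theorem 1.3 and take $B=G-K_X/2$. ∎

Some twist is needed on the boundary. Let $X$ be the product of an elliptic curve with $\mathbf P^{n-1}$. The pull-back of $\mathcal O(k)$ has $\binom{k+n-1}{n-1}$ independent sections, while its twist by a nontrivial degree zero bundle from the curve has none. So no numerical formula has an error $o(k^{n-1})$ there. The bound of Theorem 1.3, which is $O(k^{n-1})$ in this example, has the right order.

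#### 4.5.2. Optimality

We use a construction of the type introduced by Cutkosky and Srinivas [CS93]. Let $S$ be the square of an elliptic curve, with fibre classes $f_1,f_2$ and diagonal $d$. The divisors $A_0=f_1+2f_2$ and $A_1=f_1+f_2+d$ are ample, and
$$q_k(t):=\tfrac12(kA_0-tA_1)^2=2k^2-6kt+3t^2.$$
The only root of $q_k$ in $[0,k]$ is $k\sigma$, where $\sigma=1-1/\sqrt3$. For $0\le i<k\sigma$, the bundle $kA_0-iA_1$ is ample and has $q_k(i)$ independent sections. For $k\sigma<i\le k$, it has negative square, hence no sections.

Let $X=\mathbf P(\mathcal O(A_0)\oplus\mathcal O(A_0-A_1))$ and $L=\mathcal O_X(1)$, so that
$$H^0(X,kL)=\bigoplus_{i=0}^kH^0(S,kA_0-iA_1).$$
With $B_2(t)=t^2-t+\frac16$, the Euler–Maclaurin formula gives
$$h^0(X,kL)=\sum_{0\le i<k\sigma}q_k(i)=\frac{2}{3\sqrt3}\,k^3+k^2+\Big(\frac12-\sqrt3\,B_2(\{k\sigma\})\Big)k+O(1).$$
Since $\sigma$ is irrational, the coefficient of $k$ has a whole interval of limit points along every arithmetic progression. So there is no third term, even with a periodic coefficient.

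The $i$-th summand above vanishes to order $k-i$ along one of the two coordinate sections $\Sigma$ of $X\to S$. Hence all sections of $kL$ vanish along $\Sigma$ to order at least $k-\lfloor k\sigma\rfloor$, and
$$(kL)^{[3]}\le v\big(kL-(k-\lfloor k\sigma\rfloor)\Sigma\big)=6\int_0^{\lfloor k\sigma\rfloor}q_k(t)\,dt.$$
By convexity, $q_k(t)\ge2\sqrt3\,k\,(k\sigma-t)$. It follows that
$$v(kL)-(kL)^{[3]}\ge6\int_{\lfloor k\sigma\rfloor}^{k\sigma}q_k(t)\,dt\ge6\sqrt3\,\{k\sigma\}^2\,k.$$
Thus the exponent in Theorem 1.5 is optimal. Taking products with $(\mathbf P^{n-3},\mathcal O(1))$ gives both conclusions in every dimension $n\ge3$.

In this example the third coefficient is almost periodic. I do not know whether it is always so, up to $o(1)$.

#### 4.5.3. Positive characteristic

**Proposition 4.5.** *Theorem 1.3 also holds for smooth projective varieties over an algebraically closed field of characteristic $p>0$.*

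*Proof.* Lemmas 2.1, 2.2 and 2.3(i) are unchanged. Lemma 3.1 holds on $X$ for all large $q=p^e$, by Serre vanishing. Letting $e\to\infty$ in (3.2) gives (3.3), hence Corollary 3.3. The formula $h^0(L\otimes E)=\lambda_L(E)+O(\delta)$ of Lemma 4.2 follows, since its proof does not use $\mathcal F_L$.

Apply this formula to $F_*\mathcal O_X$ and to $F_*\mathcal O(K)\simeq(F_*\mathcal O_X)^\vee\otimes\mathcal O(K)$. Both have rank $p^n$, and their determinants add up to $p^nK$. So $u(L)=h(L)+h(L+K)$ satisfies
$$|u(pL)-p^nu(L)|\le C\delta_m(L)$$
for all $L$. By homogeneity and convexity, $\delta_m(p^eL)\le p^{e(n-1)}\delta_m(L)$. Since $p^{-en}u(p^eL)\to2v(L)/n!$, summing a geometric series gives $u(L)=2v(L)/n!+O(\delta)$. The proof of Theorem 1.3 in §4.2 now applies. ∎

## 5. References

- **[Ara04]** Arapura, D. *Frobenius amplitude and strong vanishing theorems for vector bundles*, Duke Math. J. **121** (2004).
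- **[BFJ09]** Boucksom, S.; Favre, C.; Jonsson, M. *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. **18** (2009).
- **[BGL24]** Boucksom, S.; Guedj, V.; Lu, C. H. *Volumes of Bott–Chern classes*, arXiv:2406.01090.
- **[Bou02]** Boucksom, S. *On the volume of a line bundle*, Internat. J. Math. **13** (2002); arXiv:math/0201031.
- **[Che15]** Chen, H. *Majorations explicites des fonctions de Hilbert–Samuel géométrique et arithmétique*, Math. Z. **279** (2015).
- **[CS93]** Cutkosky, S. D.; Srinivas, V. *On a problem of Zariski on dimensions of linear systems*, Ann. of Math. **137** (1993).
- **[DEL00]** Demailly, J.-P.; Ein, L.; Lazarsfeld, R. *A subadditivity property of multiplier ideals*, Michigan Math. J. **48** (2000).
- **[FM00]** Fujino, O.; Mori, S. *A canonical bundle formula*, J. Differential Geom. **56** (2000).
- **[Fuj94]** Fujita, T. *Approximating Zariski decomposition of big line bundles*, Kodai Math. J. **17** (1994).
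- **[Ful98]** Fulton, W. *Intersection theory*, 2nd ed., Springer (1998).
- **[Hir75]** Hironaka, H. *Flattening theorem in complex-analytic geometry*, Amer. J. Math. **97** (1975).
- **[HMM04]** Huneke, C.; McDermott, M.; Monsky, P. *Hilbert–Kunz functions for normal rings*, Math. Res. Lett. **11** (2004).
- **[Kur06]** Kurano, K. *The singular Riemann–Roch theorem and Hilbert–Kunz functions*, J. Algebra **304** (2006).
- **[Laz04]** Lazarsfeld, R. *Positivity in algebraic geometry I, II*, Springer (2004).
- **[Li21]** Li, C. *K-stability and Fujita approximation*, arXiv preprint (2021).
- **[LM09]** Lazarsfeld, R.; Mustață, M. *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. **42** (2009).
- **[Pop08]** Popovici, D. *Regularization of currents with mass control and singular Morse inequalities*, J. Differential Geom. **80** (2008); arXiv:math/0603738.
- **[Tak07]** Takagi, S. *Fujita's approximation theorem in positive characteristics*, J. Math. Kyoto Univ. **47** (2007).
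- **[Tos26]** Tosatti, V. *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153.
- **[Uen75]** Ueno, K. *Classification theory of algebraic varieties and compact complex spaces*, Lecture Notes in Math. **439**, Springer (1975).
- **[Zar62]** Zariski, O. *The theorem of Riemann–Roch for high multiples of an effective divisor on an algebraic surface*, Ann. of Math. **76** (1962).
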